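\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\Ent{\mathbf{H}}
\newcommand\Inf{\mathbf{I}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\eps{\varepsilon}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\codim{\operatorname{codim}}
\newcommand\KL{\operatorname{KL}}

\begin{document}

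\title[Density in the Freiman theorem]{Sharp density in the Freiman and Balog-Szemer\'edi-Gowers theorems in finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $A \subseteq \F_2^n$ has $|A+A| \leq K|A|$, or merely has $|A|^3/K$ additive quadruples, then for every $0 < \eps \leq 1$ the set $A$ has density at least $K^{-1}(2K)^{-\eps}$ on an affine subspace of size at least $(2K)^{-O(1/\eps)}|A|$. In particular density $\frac{1}{2K}$ is attained on a subspace of size $\exp(-O(\log^2 2K))|A|$. If $|A+A+A| \leq K|A|$, we obtain the optimal density $1/K$ on a subspace of size $(2K)^{-O(1)}|A|$. We also show that if $A$ has density $\alpha$ and $k \geq 2$, then $2kA$ contains a subspace of codimension $O(\log^{k/(k-1)}(2/\alpha))$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the question of how dense a set $A \subseteq \F_2^n$ with $|A+A| \leq K|A|$ must be on some large affine subspace.\footnote{Logarithms are to base $2$. The implied constants in $O(\cdot)$ and $\ll$ are absolute, except as indicated by subscripts. We write $kA$ for the $k$-fold sumset and $\mu_A$ for the uniform probability measure on $A$.} A random set of density $1/K$ has density $(1+o(1))/K$ on every affine subspace of bounded codimension, so $1/K$ is the most that one can ask for. Green and Tao \cite{gt} came within a factor of two of this.

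\begin{theorem}[Green-Tao]\label{gt-thm}
If $A,B \subseteq \F_2^n$ are non-empty and $|A+B| \leq K|A|^{1/2}|B|^{1/2}$, then there are a subspace $H$ with $|H| \gg K^{-O(\sqrt K)}|A|$ and $x,y \in \F_2^n$ such that
\[ |A \cap (x+H)|^{1/2}|B \cap (y+H)|^{1/2} \geq \frac{1}{2K}|H|. \]
\end{theorem}

They also obtained a version in which only the additive energy is assumed to be large, with $K^{-O(K)}$ in place of $K^{-O(\sqrt K)}$.

Later work has gone in two directions. The first keeps the density and enlarges $H$, using the almost-periodicity method of Croot and Sisask \cite{cs}. Sanders \cite{sanders} showed that if $A$ has density $\alpha$ then $\mu_A * \mu_A$ is almost periodic along a subspace of codimension $O(\log^4(2/\alpha))$. Fei \cite{fei} and Hosseini, Kelley and Lovett \cite{hkl} have recently lowered the exponent to $3$. By standard arguments this leads to density $\frac{1}{2K}$ with $|H| \geq \exp(-O(\log^3 2K))|A|$.

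The second direction makes $H$ polynomially large, at the expense of the density. Here we have the theorem of Gowers, Green, Manners and Tao \cite[Theorem 1.2]{ggmt}.

\begin{theorem}[Polynomial Freiman-Ruzsa theorem]\label{pfr}
If $|A+A| \leq K|A|$ then $A$ is covered by at most $2K^{12}$ cosets of a subspace of size at most $|A|$.
\end{theorem}

Liao \cite{liao} refined the argument, and obtained density $K^{-8}$ on an affine subspace of size at least $K^{-8}|A|$. One would like the best features of both directions at once.

\begin{conjecture}\label{conj}
In Theorem \ref{gt-thm} one may take $|H| \geq (2K)^{-O(1)}|A|$.
\end{conjecture}

We do not prove this conjecture as it stands. We prove it with the density weakened by a factor $(2K)^{\eps}$, and we prove it with no loss at all when doubling is replaced by tripling.

\begin{theorem}[First Main Theorem]\label{main1}
Let $K \geq 1$ and $0 < \eps \leq 1$, and let $A,B \subseteq \F_2^n$ be non-empty sets with $|A+B| \leq K|A|^{1/2}|B|^{1/2}$. Then there are a subspace $H$ with $|H| \geq (2K)^{-O(1/\eps)}\max(|A|,|B|)$ and $x,y \in \F_2^n$ such that
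\[ |A \cap (x+H)|^{1/2}|B \cap (y+H)|^{1/2} \geq \frac{|H|}{K(2K)^{\eps}}. \]
\end{theorem}

The choice $\eps = 1/\log 2K$ gives the following.

\begin{corollary}
Theorem \ref{gt-thm} holds with $|H| \geq \exp(-O(\log^2 2K))|A|$.\qed
\end{corollary}

The same bounds hold under the weaker hypothesis of large energy. We use the notation of \cite{gt}.

\begin{definition}[Normalised energy]
For non-empty $A_1,\dots,A_4 \subseteq \F_2^n$, let $\omega(A_1,A_2,A_3,A_4)$ be the number of solutions to $a_1+a_2+a_3+a_4 = 0$ with $a_i \in A_i$, divided by $\prod_i |A_i|^{3/4}$.
\end{definition}

\begin{theorem}[Second Main Theorem]\label{main2}
Let $K \geq 1$ and $0 < \eps \leq 1$, and suppose that $\omega(A_1,A_2,A_3,A_4) \geq 1/K$. Then there are a subspace $H$ with $|H| \geq (2K)^{-O(1/\eps)}\max_i |A_i|$ and $x_1,\dots,x_4 \in \F_2^n$ such that
\[ \prod_{i=1}^4 |A_i \cap (x_i+H)|^{1/4} \geq \frac{|H|}{K(2K)^{\eps}}. \]
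\end{theorem}

\begin{theorem}[Third Main Theorem]\label{main3}
Let $A \subseteq \F_2^n$ be non-empty with $|A+A+A| \leq K|A|$. Then there is an affine subspace $H$ with $|H| \geq (2K)^{-O(1)}|A|$ and $|A \cap H| \geq |H|/K$.
\end{theorem}

The method also bears on the polynomial Bogolyubov conjecture, which asserts that a bounded sumset of a set of density $\alpha$ contains a subspace of codimension $O(\log(2/\alpha))$. The best exponents of the logarithm known to us are $3$ for $4A$ \cite{fei,hkl} and $2$ for $8A$ \cite{hkl}. The exponent $2$ was also obtained for $12A$ by Polcyn, Reiher and Schoen \cite{prs}.

\begin{theorem}[Bogolyubov-type theorem]\label{bog}
Let $k \geq 2$ and $0 < \eps < 1$, and let $A \subseteq \F_2^n$ have density $\alpha > 0$. There is a subspace $V$ of codimension $O(\eps^{-2/(k-1)}\log^{k/(k-1)}(2/\alpha))$ such that
\[ \|\mu_A^{*k} - \mu_A^{*k} * \mu_V\|_{\ell^1} \leq \eps. \]
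In particular $2kA$ contains a subspace of codimension $O(\log^{k/(k-1)}(2/\alpha))$.
\end{theorem}

\begin{remark}
This gives the exponent $2$ for $4A$, the exponent $4/3$ for $8A$, and any exponent greater than $1$ for a bounded number of summands. By \cite[Theorem 4]{hkl}, the exponent $k/(k-1)$ in the first assertion is best possible for every $k$. The polynomial Bogolyubov conjecture itself remains open.
\end{remark}

The paper is organised as follows. Everything rests on an entropy inequality, Theorem \ref{contract}. It says that the rate at which adding a random variable $X$ pushes other variables towards uniformity is determined, up to a constant, by the linear images of $X$. In \S\ref{spread-sec} we prove a weak symmetric form of it, using the entropy version of Theorem \ref{pfr}. In \S\ref{contract-sec} we upgrade this to the sharp form by means of a potential function. Theorems \ref{main1}, \ref{main2} and \ref{bog} are deduced in \S\ref{main-sec}. In \S\ref{triple-sec} we use Theorem \ref{main2} to prove a variant of Chang's lemma with linear dimension, from which Theorem \ref{main3} follows.

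\section{The spread case}\label{spread-sec}

Let $G$ be a finite-dimensional vector space over $\F_2$, and for $V \leq G$ let $\pi_V : G \to G/V$ be the quotient map. All random variables have finite range. We write $\Ent$ for entropy and $\Inf$ for mutual information.

\begin{definition}[Families]
A \emph{family} $\cX = (X|S)$ on $G$ is a $G$-valued random variable $X$ together with a random variable $S$. Its \emph{members} are the conditional laws of $X$ given $S$, weighted by the law of $S$. Its \emph{deficiency} is
\[ D(\cX) := \dim G - \Ent(X|S). \]
For $V \leq G$ we define a family $\cX^V := (\pi_V X|S)$ on $G/V$ and a family $\cX_V := (X|\pi_V X,S)$ on $V$, translating each member of the latter into $V$. If $\cY = (Y|T)$, we set $\cX + \cY := (X+Y|S,T)$, where $(X,S)$ and $(Y,T)$ are taken to be independent.
\end{definition}

Translating the members of a family will never affect anything. A single random variable, or its law, is regarded as a family with $S$ constant. The chain rule gives
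\begin{equation}\label{chain}
D(\cX) = D(\cX^V) + D(\cX_V), \qquad D((\cX_V)^{V'}) = D(\cX^{V'}) - D(\cX^V)
\end{equation}
for $V' \leq V$. Since conditioning does not increase entropy, we have
\begin{equation}\label{mono}
D(\cX+\cY) \leq D(\cX), \qquad D((\cX+\cY)_V) \leq D(\cX_V + \cY_V),
\end{equation}
and hence
\begin{equation}\label{split}
D(\cX+\cY) \leq D(\cX^V + \cY^V) + D(\cX_V + \cY_V).
\end{equation}

\begin{definition}[Spread families]
A family $\cX$ is \emph{$a$-spread} if $D(\cX^V) \leq a \codim V$ for every $V \leq G$.
\end{definition}

\begin{lemma}[Passing to a spread family]\label{reg}
Let $\cX$ be a family and $a > 0$. There is a subspace $V$ with $\codim V \leq D(\cX)/a$ such that $\cX_V$ is $a$-spread. If $G \neq 0$ and $D(\cX) \leq a \dim G$, one may take $V \neq 0$.
\end{lemma}

\begin{proof}
Let $V$ maximise $D(\cX^V) - a\codim V$, and among the maximisers let it have the largest dimension. Comparison with $G$ gives the bound on the codimension and the last assertion. Comparison with the subspaces of $V$, using \eqref{chain}, shows that $\cX_V$ is $a$-spread.
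\end{proof}

Our key inequality is the following.

\begin{theorem}[Entropy contraction]\label{contract}
There is an absolute constant $C_0 \geq 1$ such that, if $a > 0$ and $\cX$ is $a$-spread, then $D(\cX + \cY) \leq C_0 a D(\cY)$ for every family $\cY$.
\end{theorem}

This is sharp up to the constant, since spreadness is the same inequality with $C_0 = 1$ and with $\cY$ uniform on a subspace. For Bernoulli noise, comparisons of this kind with coordinate projections are due to Samorodnitsky \cite{sam}.

Let $(X_i,S_i)$ be independent copies of $(X,S)$, and put
\[ \cX^- := \cX + \cX, \qquad \cX^+ := (X_1|X_1+X_2,S_1,S_2). \]
Then
\begin{equation}\label{pm}
D(\cX^+) + D(\cX^-) = 2D(\cX), \qquad (\cX^+)_V = (\cX_V)^+.
\end{equation}
Let $\rho(a) \leq 1$ be the least number such that $D(\cX^-) \leq \rho(a)D(\cX)$ for all $a$-spread families $\cX$ on all spaces $G$. In this section we prove the following.

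\begin{proposition}[Weak contraction]\label{weak}
We have $\rho(a) \leq 100a^{c}$, where $c := 1/100$.
\end{proposition}

The proof uses the four-variable calculation of \cite{ggmt}. It is a counterpart, for variables close to uniform, of arguments of Cohen and Zakharov \cite{cz} and especially of Park \cite{park} for variables of small entropy.

We need two results from \cite{ggmt}. Write $d[X;Y] := \Ent(X'+Y') - \frac12\Ent(X) - \frac12\Ent(Y)$, where $X',Y'$ are independent copies of $X,Y$. The first result \cite[Theorem 1.8]{ggmt} is that for any $X,Y$ there is a subspace $H$ with $d[X;\mu_H] + d[Y;\mu_H] \leq 11d[X;Y]$. Since $2d[X;\mu_H] = \Ent(\pi_H X) + D(X_H)$, this reads
\begin{equation}\label{epfr}
\Ent(\pi_H X) + D(X_H) + \Ent(\pi_H Y) + D(Y_H) \leq 22\,d[X;Y].
\end{equation}
The second \cite[Lemma A.2]{ggmt} is that for jointly distributed $X,Y$ with $Z = X+Y$,
\begin{equation}\label{ebsg}
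\E_z\, d[(X|Z=z);(Y|Z=z)] \leq 3\Inf(X:Y) + 2\Ent(Z) - \Ent(X) - \Ent(Y).
\end{equation}

\begin{lemma}\label{step}
If $\cX^+$ is $a$-spread then $131\,D(\cX^-) \leq (130\rho(a) + 4a)D(\cX)$.
\end{lemma}

\begin{proof}
Write $L := D(\cX)$, $s := D(\cX^-)$ and $s^{\pm} := D(\cX^{\pm} + \cX^{\pm})$. Take four independent copies $(X_i,S_i)$, let $T := (X_1+X_2+X_3+X_4,S_1,\dots,S_4)$, and put
\[ I := \Inf(X_1+X_2 : X_1+X_3 \mid T). \]
We have $\cX^+ + \cX^+ = (X_1+X_3|X_1+X_2,T)$ and $(\cX^-)^+ = (X_1+X_3|T)$. By \eqref{pm}, therefore,
\begin{equation}\label{fib}
s^+ + s^- = 2s + I.
\end{equation}
The family $\cX^-$ is also $a$-spread, because $D((\cX^-)^V) \leq D(\cX^V) \leq D((\cX^+)^V)$. Hence $s^+ + s^- \leq 2\rho(a)L$, and so
\begin{equation}\label{Ibound}
I \leq 2\rho(a)L - 2s.
\end{equation}

Let $P,P'$ be independent random members of $\cX^+$, and let $Q := P * P'$. Apply \eqref{ebsg} to $X_1+X_3$ and $X_2+X_3$, conditionally on $T$, and average. By symmetry in the four copies, the entropy terms cancel and the mutual information is $I$. Thus $\E\, d[Q;Q] \leq 3I$.

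For each $P,P'$, \eqref{epfr} provides $H$ with $\theta + D(Q_H) \leq 11d[Q;Q]$, where $\theta := \Ent(\pi_H Q)$. Note that $\Ent(\pi_H P)$ and $\Ent(\pi_H P')$ are at most $\theta$. By Lemma \ref{reg} there is a subspace $V$, \emph{depending only on $P$}, such that $\codim V \leq 2D(P)$ and $P_V$ is $\frac12$-spread. If $r := \dim V/(V \cap H)$ then
\[ r/2 \geq D((P_V)^{V \cap H}) \geq r - \theta, \]
so $r \leq 2\theta$. It follows that
\[ D((P')^V) \geq D((P')^{V+H}) \geq \codim(V+H) - \theta \geq \codim H - 3\theta, \]
and hence
\[ D(Q) = \codim H - \theta + D(Q_H) \leq D((P')^V) + 22\,d[Q;Q]. \]
For fixed $P$, the average of $D((P')^V)$ is at most $a\codim V \leq 2aD(P)$. Averaging over $P$ too, we get $s^+ \leq 4aL + 66I$. Since $s^- \leq s$, \eqref{fib} gives $s^+ \geq s + I$. Thus $s \leq 4aL + 65I$, and the lemma follows from \eqref{Ibound}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak}]
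Let $a > 0$ and $\lambda := (130\rho(2a) + 8a)/131$. We show by induction on $\dim G$ that $D(\cX^-) \leq \lambda D(\cX)$ for every $a$-spread $\cX$, the case $G = 0$ being trivial.

We have $D(\cX^+) \leq 2a\dim G$. By Lemma \ref{reg} and \eqref{pm}, there is therefore $V \neq 0$ such that $(\cX_V)^+$ is $2a$-spread. The desired inequality holds for $\cX_V$ by Lemma \ref{step}, and for the $a$-spread family $\cX^V$ by induction. It then holds for $\cX$ by \eqref{chain} and \eqref{split}.

Thus $\rho(a) \leq \frac{130}{131}\rho(2a) + \frac{8}{131}a$. The proposition is trivial for $a \geq 1$ and for $a = 0$. Since $100 \cdot \frac{130}{131}2^c + \frac{8}{131} < 100$, it passes from $2a$ to $a$ whenever $0 < a < 1$.
\end{proof}

\section{Proof of Theorem \ref{contract}}\label{contract-sec}

By averaging over members, we may assume that $\cY$ is a single random variable $Y$. Write $Y_z$ for the members of $Y^+$. Thus $Y_z$ is the law of $Y_1$ given $Y_1+Y_2 = z$, and $\E_z$ denotes the average over $z$ with the law of $Y_1+Y_2$.

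Our first lemma is an entropy form of the Croot-Sisask argument with just two samples. The resampling in its proof also appears in \cite{fei}.

\begin{lemma}[Two samples]\label{two}
We have
\[ 2D(\cX+Y) \leq \E_z\big( D(\cX+Y_z) + D(\cX + (Y_z)^-) \big). \]
\end{lemma}

\begin{proof}
We may assume that $\cX$ is a single variable $X$. Let $Z := Y_1+Y_2$, let $(Y_3,Y_4)$ be a copy of $(Y_1,Y_2)$ conditionally independent of it given $Z$, and let $X$ be independent of all of these. Put $X' := X+Y_1+Y_3$. Then $X'+Y_3 = X+Y_1$ and $X'+Y_4 = X+Y_2$. Since $Y_3$ and $Y_4$ are independent, submodularity gives
\[ 2\Ent(X+Y) \geq \Ent(X'|Y_3) + \Ent(X'|Y_4) \geq \Ent(X'|Y_3,Y_4) + \Ent(X'). \]
The first term on the right equals $\Ent(X+Y_1|Z)$, and the second is at least $\Ent(X+Y_1+Y_3|Z)$.
\end{proof}

We now build a potential function which obeys the reverse inequality. For $t > 0$ put
\[ \Gamma_t(Y) := \min_{V \leq G}\big( \codim V + tD(Y_V) \big). \]
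By \eqref{pm} we have $\E_z D((Y_z)_V) \leq 2D(Y_V)$ for each $V$, and so
\begin{equation}\label{halve}
\E_z \Gamma_{t/2}(Y_z) \leq \Gamma_t(Y).
\end{equation}
The quantities $\Gamma_t$ can be computed from a filtration of Harder-Narasimhan type.

\begin{lemma}[Slopes]\label{slopes}
For each $Y$ there are positive integers $n_1,\dots,n_r$ and reals $\sigma_1 \geq \dots \geq \sigma_r \geq 0$ such that, for all $t > 0$,
\[ \Gamma_t(Y) = \sum_i n_i\min(1,t\sigma_i), \qquad \Gamma_t(Y^-) \leq \sum_i n_i \min(1,100t\sigma_i^{1+c}). \]
Moreover the law of $Y$ is invariant under a subspace of codimension $\sum_{\sigma_i > 0} n_i$.
\end{lemma}

\begin{proof}
Write $f(V) := D(Y^V)$ and $V_0 := G$. So long as $V_{i-1} \neq 0$, choose a proper subspace $V_i$ of $V_{i-1}$ to maximise
\[ \sigma_i := (f(V_i) - f(V_{i-1}))/n_i, \qquad \text{where } n_i := \dim V_{i-1}/V_i. \]
Maximality implies that $\sigma_{i+1} \leq \sigma_i$, and that the family $\cY_i := (Y_{V_{i-1}})^{V_i}$, which has deficiency $n_i\sigma_i$, is $\sigma_i$-spread. We have $D(Y_{V_i}) = \sum_{l > i} n_l\sigma_l$. This gives the last assertion, and also the upper bound for $\Gamma_t(Y)$, on taking $V = V_i$ for a suitable $i$. Similarly \eqref{mono}, \eqref{split} and Proposition \ref{weak} give
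\[ D((Y^-)_{V_i}) \leq \sum_{l > i} D(\cY_l^-) \leq \sum_{l > i} 100n_l\sigma_l^{1+c}, \]
which yields the bound for $\Gamma_t(Y^-)$.

For the lower bound on $\Gamma_t(Y)$, let $V$ be arbitrary and put $k_i := \dim (V+V_{i-1})/(V+V_i)$. Then $0 \leq k_i \leq n_i$ and $\sum_i k_i = \codim V$. Submodularity of entropy gives $f(U) + f(U') \leq f(U \cap U') + f(U+U')$ for all subspaces $U,U'$. Hence
\[ f(V+V_i) - f(V+V_{i-1}) \leq f((V+V_i) \cap V_{i-1}) - f(V_{i-1}) \leq \sigma_i k_i. \]
Summing, we get $f(V) \leq \sum_i \sigma_i k_i$, and therefore
\[ \codim V + tD(Y_V) \geq \sum_i \big(k_i + t\sigma_i(n_i-k_i)\big) \geq \sum_i n_i\min(1,t\sigma_i). \qedhere \]
\end{proof}

Fix an absolute constant $t_0$ with $(t_0/2)^{1+c} > 10100\,t_0$. Let $t$ be a real random variable with $\Prob(t \geq x) = (t_0/x)^{1+c}$ for $x \geq t_0$, so that $\E t = 101t_0$. Define
\[ \Phi(Y) := \E_t \Gamma_t(Y), \qquad \Delta(Y) := 2\E_t\Gamma_{t/2}(Y) - \Phi(Y) - \Phi(Y^-). \]
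Then $\Phi$ is a continuous function of the law of $Y$, and $\Phi(Y) \leq 101t_0D(Y)$.

\begin{lemma}[The potential decreases]\label{gap}
We have $\Delta(Y) \geq 0$. If equality holds, then the law of $Y$ is invariant under a subspace of codimension $\Phi(Y)$.
\end{lemma}

\begin{proof}
The quantity $2\min(1,t\sigma/2) - \min(1,t\sigma)$ is non-negative, and equals $1$ when $t\sigma \geq 2$. Lemma \ref{slopes} therefore gives
\[ \Delta(Y) \geq \sum_i n_i\Big( \min\big(1,(t_0\sigma_i/2)^{1+c}\big) - \min\big(1,10100\,t_0\sigma_i^{1+c}\big) \Big). \]
Each term is non-negative, and is positive if $0 < \sigma_i < 2/t_0$. So if $\Delta(Y) = 0$ then every non-zero $\sigma_i$ is at least $2/t_0$, and $\Phi(Y) = \sum_{\sigma_i > 0}n_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contract}]
Let $\Psi(Y) := D(\cX+Y) - a\Phi(Y)$, and let $Y$ maximise $\Psi$ over all laws on $G$. By \eqref{halve},
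\[ \E_z\big( \Phi(Y_z) + \Phi((Y_z)^-) + \Delta(Y_z) \big) \leq 2\Phi(Y). \]
Together with Lemma \ref{two}, this gives
\[ 2\Psi(Y) \leq \E_z\big( \Psi(Y_z) + \Psi((Y_z)^-) - a\Delta(Y_z) \big). \]
It follows that every $Y_z$ is itself a maximiser and has $\Delta(Y_z) = 0$. By Lemma \ref{gap}, $Y_z$ is invariant under a subspace $V$ of codimension $\Phi(Y_z)$. Hence
\[ D(\cX+Y_z) = D((\cX+Y_z)^V) \leq D(\cX^V) \leq a\Phi(Y_z). \]
The maximum of $\Psi$ is thus at most $0$, and the theorem holds with $C_0 = 101t_0$.
\end{proof}

\section{Proof of Theorems \ref{main1}, \ref{main2} and \ref{bog}}\label{main-sec}

\begin{proof}[Proof of Theorem \ref{bog}]
Let $X_1,\dots,X_k$ be independent copies of a variable $X$ uniform on $A$, and put $L := \log(2/\alpha) \geq D(X)$. Apply Lemma \ref{reg} with $a := C_0^{-1}(\eps^2/2L)^{1/(k-1)}$. This gives a subspace $V$ of the required codimension such that $X_V$ is $a$-spread. By \eqref{mono} and $k-1$ applications of Theorem \ref{contract},
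\[ D((X_1+\dots+X_k)_V) \leq (C_0a)^{k-1}L = \eps^2/2. \]
The left side is the Kullback-Leibler divergence $\KL(\mu_A^{*k}\,\|\,\mu_A^{*k}*\mu_V)$, so the first assertion follows from Pinsker's inequality. With $\eps = \frac12$, the measure $\mu_A^{*k}$ is within $\ell^1$ distance $1$ of its translate by any $v \in V$. Hence $kA$ meets $kA+v$, and $V \subseteq 2kA$.
\end{proof}

For the main theorems we combine Theorem \ref{contract} with \eqref{epfr}. Put $C_1 := 484C_0$.

\begin{lemma}\label{local}
Let $X,Y$ be independent with $d[X;Y] \leq d$, and let $R > 0$. Then there is a subspace $H$ with
\[ \dim H \geq \tfrac12(\Ent(X)+\Ent(Y)) - 11d - R, \qquad D((X+Y)_H) \leq C_1d^2/R. \]
\end{lemma}

\begin{proof}
Let $H_0$ be the subspace in \eqref{epfr}. We have $\dim H_0 \geq \Ent(X) - \Ent(\pi_{H_0}X)$, and likewise for $Y$, so $\dim H_0 \geq \frac12(\Ent(X)+\Ent(Y)) - 11d$. If $d = 0$ we take $H = H_0$. Otherwise, Lemma \ref{reg} gives $H \leq H_0$ of codimension at most $R$ in $H_0$ such that $X_H$ is $(22d/R)$-spread. Since $D(Y_H) \leq D(Y_{H_0}) \leq 22d$, the claim follows from \eqref{mono} and Theorem \ref{contract}.
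\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $\ell := \log 2K$ and $\Pi := \prod_i|A_i|$. Let $N \geq \Pi^{3/4}/K$ be the number of solutions to $a_1+a_2+a_3+a_4 = 0$ with $a_i \in A_i$. Since $N \leq \Pi/|A_i|$, we have $|A_i| \leq K\Pi^{1/4}$ for each $i$.

Choose a solution uniformly at random, and put $z := a_1+a_2$ and $u := a_1+a_3$. Let $r_{ij}(x)$ be the number of representations of $x$ as a sum of an element of $A_i$ and an element of $A_j$. Define
\[ \phi := \frac12\log\frac{\Pi^{1/2}}{r_{12}(z)r_{34}(z)}, \qquad \chi(u) := \frac12\log\frac{\Pi^{1/2}}{r_{13}(u)r_{24}(u)}. \]
These are non-negative, because $r_{ij} \leq |A_i|^{1/2}|A_j|^{1/2}$. By Cauchy-Schwarz,
\[ \E 2^{\phi} = \frac{\Pi^{1/4}}{N}\sum_x \big(r_{12}(x)r_{34}(x)\big)^{1/2} \leq \frac{\Pi^{3/4}}{N} \leq K, \]
and similarly $\E 2^{\chi} \leq K$. Hence $\E\phi \leq \log K$, and both $\E\phi^2$ and $\E\chi^2$ are $O(\ell^2)$.

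Put $\bar\phi(u) := \E(\phi|u)$ and $d(u) := \bar\phi(u) + \chi(u)$, so that $\E d(u)^2 \ll \ell^2$. Let $R := C\ell/\eps$, with $C \geq 2$ a sufficiently large absolute constant. We may then fix a value of $u$ for which
\begin{equation}\label{goodu}
\bar\phi(u) + C_1d(u)^2/R \leq \log K + \eps\ell.
\end{equation}
In particular $d(u) \leq R$.

From now on we condition on this value of $u$, as in the usual dependent random choice argument. The variables $a_1$ and $a_2$ become independent, and uniform on sets of sizes $r_{13}(u)$ and $r_{24}(u)$. Thus
\[ \tfrac12(\Ent(a_1) + \Ent(a_2)) = \tfrac14\log\Pi - \chi(u). \]
Gibbs' inequality states that $\Ent(z) \leq \E\log(1/q(z))$ for any probability measure $q$. Averaging it over $q = r_{12}/|A_1||A_2|$ and $q = r_{34}/|A_3||A_4|$ gives $\Ent(z) \leq \frac14\log\Pi + \bar\phi(u)$. Hence $d[a_1;a_2] \leq d(u)$, and Lemma \ref{local} provides a subspace $H$ with
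\[ \dim H \geq \tfrac14\log\Pi - 13R, \qquad D(z_H) \leq C_1d(u)^2/R. \]
This $H$ has the required size.

Let $\rho_i$ be the largest density of $A_i$ on a coset of $H$. The mean of $r_{12}$ on any coset of $H$ is at most $\min(|A_1|\rho_2,|A_2|\rho_1) \leq (|A_1||A_2|\rho_1\rho_2)^{1/2}$. Gibbs' inequality on each coset therefore gives
\[ \E\log r_{12}(z) \leq D(z_H) + \tfrac12\log(|A_1||A_2|\rho_1\rho_2). \]
Adding the corresponding bound for $r_{34}$ and rearranging, we obtain
\[ \tfrac14\log(\rho_1\rho_2\rho_3\rho_4) \geq -\bar\phi(u) - D(z_H) \geq -\log K - \eps\ell, \]
by \eqref{goodu}. This is the desired conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Cauchy-Schwarz gives $\omega(A,B,A,B) \geq 1/K$. Apply Theorem \ref{main2}, and take $x+H$ and $y+H$ to be cosets on which $A$ and $B$ respectively are densest.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{triple-sec}

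Let $\widehat G$ be the dual of $G$. For non-empty $A \subseteq G$ write $\hat\mu_A(\xi) := \E_{a \in A}(-1)^{\xi \cdot a}$ and $\Spec_\eta(A) := \{\xi \in \widehat G : |\hat\mu_A(\xi)| \geq \eta\}$. Suppose that $A$ has density at least $2^{-L}$, where $L \geq 1$. Chang's lemma \cite{chang} states that $\Spec_\eta(A)$ spans a space of dimension $O(\eta^{-2}L)$. Bloom \cite{bloom} showed that a proportion $\gg \eta$ of it lies in a space of dimension $O(\eta^{-1}L)$. We shall remove the dependence of the dimension on $\eta$.

\begin{theorem}[Chang's lemma with linear dimension]\label{spec}
Let $\delta > 0$ and $0 < \eta \leq 1$, let $A$ be as above, and let $\nu$ be a probability measure on $\Spec_\eta(A)$. Then there is a subspace $W \leq \widehat G$ with $\dim W \ll_\delta L$ and $\nu(W) \geq \eta^{2+\delta}$.
\end{theorem}

The exponent $2$ cannot be lowered. Indeed the Hamming ball of radius $n/2$ has $n$ independent Fourier coefficients of size $\gg n^{-1/2}$.

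In what follows, \emph{measure} means a non-zero, non-negative measure of total mass at most $1$, and $m$ is a positive even integer. For a measure $\nu$ on $\widehat G$, put $\check\nu(x) := \sum_\xi\nu(\xi)(-1)^{\xi \cdot x}$ and
\[ \tau_m(\nu) := -\tfrac1m\log\nu^{*m}(0) = -\log\|\check\nu\|_{m}, \]
the norm being taken with respect to $\mu_G$. Then $\tau_m(\nu)$ is non-negative and non-increasing in $m$, and $\nu^{*m}$ attains its maximum at $0$. We shall alternate between two operations: one reduces $m$ by passing to a quotient, and the other reduces $\tau$ by discarding part of $\nu$.

\begin{lemma}[Level sets]\label{level}
If $\tau_m(\nu) \leq j$, then there is $A \subseteq G$ of density at least $2^{-mj-2}$ such that $\sum_\xi \nu(\xi)|\hat\mu_{A'}(\xi)| \geq 2^{-j-1}$ for every non-empty $A' \subseteq A$.
\end{lemma}

\begin{proof}
Since $|\check\nu| \leq 1$ and $\E\check\nu^m \geq 2^{-mj}$, we have $|\check\nu| \geq 2^{-j-1}$ on a set of density at least $2^{-mj-1}$. Let $A$ be the larger of the two parts of this set on which $\check\nu$ has constant sign, and average $\check\nu$ over $A'$.
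\end{proof}

\begin{lemma}[Passing to a quotient]\label{quot}
Let $M \geq 1$ be an integer and let $j \geq 1$. If $\tau_{Mm}(\nu) \leq j$, then there is $W \leq \widehat G$ with $\dim W \ll_M mj$ such that the image $\bar\nu$ of $\nu$ in $\widehat G/W$ satisfies $\tau_m(\bar\nu) \leq 3j+2$.
\end{lemma}

\begin{proof}
Lemma \ref{level} gives a set $A$ of density at least $2^{-L}$, where $L := Mmj+2$. Suppose that $A' := A \cap (x+V)$ has density $\alpha' \geq 2^{-L}$ in $x+V$, as it does for $V = G$. Let $F$ be the density of $\mu_{A'} * \mu_{A'}$ with respect to $\mu_V$, and take norms with respect to $\mu_V$. Then $\omega(A',A',A',A') = \alpha'\|F\|_2^2 \geq 2^{-L}$.

If $\|F\|_2^2 > 2^{mj}$, apply Theorem \ref{main2} inside $V$, with $\eps := 1/(6M)$. Since $\eps(L+1) \leq mj/2$, we find an affine subspace of $x+V$, of relative codimension $O_M(mj)$, on which $A$ has density at least $2^{mj/2}\alpha'$. This can happen at most $4M$ times. We therefore reach a subspace $V$ of codimension $O_M(mj)$ for which $\|F\|_2^2 \leq 2^{mj}$.

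By Lemma \ref{level}, Cauchy-Schwarz and H\"older,
\[ 2^{-2j-2} \leq \sum_\xi\nu(\xi)\hat\mu_{A'}(\xi)^2 = \E_{v \in V}F(v)\check\nu(v) \leq \|F\|_2^{2/m}\|\check\nu\|_{L^m(V)} \leq 2^j\|\check\nu\|_{L^m(V)}. \]
Take $W := V^\perp$, so that $\check\nu|_V$ is the transform of $\bar\nu$.
\end{proof}

\begin{lemma}[Localisation]\label{loc}
For $0 < \delta \leq \frac18$ there is an integer $M = M(\delta) \geq 1$ with the following property. If $\tau_m(\nu) \leq j$, then there is a measure $\nu' \leq 2^{(2+7\delta)j+2}\nu$ with $\tau_{Mm}(\nu') \leq \delta j + M$.
\end{lemma}

\begin{proof}
Let $R$ be an integer with $\ln R \geq 24/\delta^4$. Apply the pigeonhole principle to the numbers $q = 2^i\lceil 2/\delta\rceil Rm$, $i = 0,1,2,\dots$. We find one with $q \ll_\delta m$ and
\[ \tau_q(\nu) - \tau_{2q}(\nu) \leq \delta j/2R. \]
Put $k_0 := q/R$, an integer which is at least $2/\delta$.

Write $p_k := \nu^{*k}$. Let $(\xi_1,\dots,\xi_q)$ have law proportional to the restriction of $\nu^{\otimes q}$ to the tuples with sum zero. Then $\Sigma_k := \xi_1+\dots+\xi_k$ has law $p_kp_{q-k}/p_q(0)$. Put $h_k := -\E\log p_k(\Sigma_k) \geq 0$. By Jensen and Cauchy-Schwarz,
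\[ h_k \leq 2\log\frac{\sum_\zeta p_k(\zeta)^{1/2}p_{q-k}(\zeta)}{p_q(0)} \leq \log\frac{p_{2q-2k}(0)}{p_q(0)^2} \leq 2q\tau_q(\nu) - (2q-2k)\tau_{2q}(\nu). \]
Consequently
\begin{equation}\label{hk}
h_k \leq (2+\delta)kj \qquad (k_0 \leq k \leq q).
\end{equation}

Given $\Sigma_k = \zeta$, the tuple $(\xi_1,\dots,\xi_k)$ has a law $P_\zeta$ equal to $\nu^{\otimes k}/p_k(\zeta)$ on the tuples with sum $\zeta$. Each marginal of $P_\zeta$ is $\nu_\zeta(\xi) := \nu(\xi)p_{k-1}(\zeta+\xi)/p_k(\zeta)$. Put $\lambda := \log(\nu_{\Sigma_k}(\xi_k)/\nu(\xi_k))$. Then $\E\lambda = h_k - h_{k-1}$, and
\[ c_k := \E_\zeta\KL(P_\zeta\,\|\,\nu_\zeta^{\otimes k}) = h_k - k(h_k - h_{k-1}). \]
In particular $\E\lambda \leq h_k/k$. By telescoping and \eqref{hk},
\[ \sum_{k_0 < k \leq q}\frac{c_k}{k(k-1)} = \frac{h_{k_0}}{k_0} - \frac{h_q}{q} \leq 3j. \]
We may therefore fix $k \in (k_0,q]$ with $c_k/k \leq 3j/\ln R \leq \delta^4j/8$.

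Since $\log x \leq x$, the negative part of $\lambda$ has mean at most $1$. So the positive part has mean at most $(2+\delta)j+1$. By Markov's inequality, $\lambda \leq t := (2+7\delta)j+2$ with probability at least $2\delta$.

Let $E_\zeta := \{\xi : \nu_\zeta(\xi) \leq 2^t\nu(\xi)\}$. Let $\mathcal E_\zeta$ be the set of $k$-tuples which have sum $\zeta$ and have at least $\delta k$ entries in $E_\zeta$. The expected number of $i \leq k$ with $\xi_i \in E_{\Sigma_k}$ is at least $2\delta k$, so $\E_\zeta P_\zeta(\mathcal E_\zeta) \geq \delta$. Thus $P_\zeta(\mathcal E_\zeta) \geq \delta/2$ with probability at least $\delta/2$, and we may fix such a $\zeta$ with $\KL(P_\zeta\,\|\,\nu_\zeta^{\otimes k}) \leq 2c_k/\delta$. The standard inequality $\KL(P\,\|\,Q) \geq P(\mathcal E)\log(1/Q(\mathcal E)) - 1$ now gives
\[ \nu_\zeta^{\otimes k}(\mathcal E_\zeta) \geq 2^{-4c_k/\delta^2 - 2/\delta}. \]

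Let $\nu'$ be the restriction of $\nu_\zeta$ to $E_\zeta$, and let $m'$ be an even integer in $[\delta k/2,\delta k]$. Taking a union bound over the positions of $m'$ entries in $E_\zeta$, and fixing the other entries, we see that $\nu_\zeta^{\otimes k}(\mathcal E_\zeta) \leq 2^k(\nu')^{*m'}(0)$. Hence
\[ \tau_{m'}(\nu') \leq \frac{2}{\delta k}\Big(k + \frac{4c_k}{\delta^2} + \frac2\delta\Big) \leq \delta j + \frac4\delta. \]
Since $m' \leq q \ll_\delta m$, the lemma follows.
\end{proof}

Iterating the last two lemmas gives the following.

\begin{corollary}\label{iter}
Let $0 < \delta \leq \frac18$ and $j \geq 1$. If $\tau_m(\nu) \leq j$, then there is $W \leq \widehat G$ with $\dim W \ll_\delta mj$ and $\nu(W) \gg_\delta 2^{-(2+32\delta)j}$.
\end{corollary}

\begin{proof}
Let $M = M(\delta)$ and $j_* := (3M+2)/\delta$. Suppose first that $j \leq j_*$, and apply Lemma \ref{level} with $j_*$ in place of $j$. The resulting set $A$ has $\nu(\Spec_\eta(A)) \geq \eta$, where $\eta := 2^{-j_*-2}$. Chang's lemma then gives $W$ with $\dim W \ll_\delta m$ and $\nu(W) \gg_\delta 1$.

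If $j > j_*$, apply Lemma \ref{loc} and then Lemma \ref{quot}. We obtain $\nu' \leq 2^{(2+8\delta)j}\nu$ and a subspace of dimension $O_\delta(mj)$, modulo which $\nu'$ has
\[ \tau_m \leq 3(\delta j+M)+2 \leq 4\delta j. \]
Repeat this in the quotient, with $4\delta j$ in place of $j$, until the first case is reached. Then pull the resulting subspace back to $\widehat G$. Both the dimensions and the exponents form geometric series with ratio $4\delta$, and $(2+8\delta)/(1-4\delta) \leq 2+32\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
It suffices to obtain $\nu(W) \geq \eta^{2+O(\delta)}$ for $\delta \leq \frac18$. Write $\eta = 2^{-j}$. If $j = O_\delta(1)$ we are done by Chang's lemma, so we may assume that $j$ is large in terms of $\delta$. If $j > L/\delta$, then Parseval gives $|\Spec_\eta(A)| \leq \eta^{-2-\delta}$, and a one-dimensional $W$ will do.

Otherwise let $m$ be the least even integer with $m \geq L/\delta j$, so that $mj \ll_\delta L$. We use an observation of Shkredov \cite{shk}. The function $g(x) := \sum_\xi\nu(\xi)\operatorname{sgn}(\hat\mu_A(\xi))(-1)^{\xi \cdot x}$ has mean at least $\eta$ on $A$, and so
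\[ \nu^{*m}(0) \geq \E g^m \geq 2^{-L}\eta^m. \]
Thus $\tau_m(\nu) \leq (1+\delta)j$, and Corollary \ref{iter} applies. Its implied constant is absorbed by a factor $\eta^\delta$.
\end{proof}

\begin{corollary}\label{weights}
Let $B \subseteq G$ have density at least $2^{-L}$, where $L \geq 1$, and let $w : \widehat G \to [0,\infty)$. Then there is $W \leq \widehat G$ with $\dim W \ll L$ and
\[ \sum_{\xi \in \widehat G}w(\xi)\hat\mu_B(\xi)^4 \leq w(W) := \sum_{\xi \in W}w(\xi). \]
\end{corollary}

\begin{proof}
For $i \geq 4$ let $\Lambda_i := \{\xi : 2^{-i-1} < |\hat\mu_B(\xi)| \leq 2^{-i}\}$. Theorem \ref{spec}, with $\delta = 1$, gives a subspace $W_i$ of dimension $O(L)$ with $w(W_i \cap \Lambda_i) \geq 2^{-3i-3}w(\Lambda_i)$. The total contribution of the sets $\Lambda_i$ to the left side is therefore at most
\[ \sum_{i \geq 4}2^{3-i}w(W_i \cap \Lambda_i) \leq \max_i w(W_i \cap \Lambda_i). \]
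Let $W$ be spanned by a $W_i$ attaining this maximum, together with $\Spec_{1/16}(B)$. By Chang's lemma, $\dim W \ll L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We have $|A+A| \leq K|A|$. By Theorem \ref{pfr}, $A$ is covered by at most $2K^{12}$ cosets of a subspace $G$ with $|G| \leq |A|$. Call the non-empty intersections of $A$ with these cosets \emph{fibres}, and let $B$ be the largest fibre. Then
\[ |G| \geq |B| \geq |A|/2K^{12} \geq |G|/2K^{12}. \]
As $A'$ ranges over the fibres, the sets $A'+B+B$ are disjoint subsets of $A+A+A$. Some fibre $A'$ therefore satisfies $|A'+B+B| \leq K|A'|$.

Translate $A'$ and $B$ into $G$, and apply Corollary \ref{weights} with $w := \hat\mu_{A'}^2$. Let $H := W^\perp \leq G$, so that $|H| \geq (2K)^{-O(1)}|A|$. Let $\rho$ be the largest density of $A'$ on a coset of $H$. By Cauchy-Schwarz and Parseval,
\[ \frac{|G|}{K|A'|} \leq \sum_\xi\hat\mu_{A'}(\xi)^2\hat\mu_B(\xi)^4 \leq \sum_{\xi \in W}\hat\mu_{A'}(\xi)^2 = |G|\sum_x(\mu_{A'} * \mu_H)(x)^2 \leq \frac{\rho|G|}{|A'|}. \]
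Thus $\rho \geq 1/K$, as required.
\end{proof}

\begin{remark}
The proof of Corollary \ref{weights} works with $|\hat\mu_B|^p$ in place of $\hat\mu_B^4$ for any $p > 2$, the dimension being $O_p(L)$. To treat doubling in the same way as tripling one would need the endpoint $p = 2$, which we have not been able to reach.
\end{remark}

\end{document}
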